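\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[The Fefferman-Phong inequality with minimal regularity]
{On the number of derivatives needed for the Fefferman-Phong inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fefferman-Phong inequality, sharp G\aa rding inequality,
$\alpha$-modulation spaces, pseudo-differential operators}

\subjclass[2020]{35S05, 42B35, 47G30}

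\maketitle

\section{Introduction}\label{section1}
The sharp G\aa rding inequality of H\"ormander \cite{Hormander-1} and
Lax-Nirenberg \cite{Lax-Nirenberg} says that a pseudo-differential operator
of order one with a non-negative symbol is bounded from below on $L^2(\R^n)$.
For scalar symbols, Fefferman-Phong \cite{Fefferman-Phong} raised the order
to two: every non-negative $a\in S^2_{1,0}$ satisfies
\begin{equation}\label{FP}
\re\langle \Op_\tau(a)f,f\rangle \ge -C\|f\|_{L^2}^2
\qquad\text{for all $f\in\calS(\R^n)$}
\end{equation}
with some constant $C$. Here $\Op_0(a)=a(X,D)$ is the standard quantization,
$\Op_{1/2}$ is the Weyl quantization, and $\tau\in[0,1/2]$ is fixed throughout.
Their proof uses a large, unspecified number of derivatives of $a$,
and several authors have studied how many are really needed.
Bony \cite{Bony} proved \eqref{FP} for non-negative symbols whose derivatives
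of all orders $\ge4$ are bounded.
Symbols which are smooth in $\xi$ but of limited regularity in $x$ were
treated by Tataru \cite{Tataru}.
Lerner-Morimoto \cite{Lerner-Morimoto} obtained the explicit count
$2n+4+\epsilon$ by showing that it is enough for the fourth derivatives
to lie in the class $M^{\infty,1}$ of Sj\"ostrand \cite{Sjostrand}.
Boulkhemair \cite{Boulkhemair-2} lowered the count to $n/2+4+\epsilon$ for
symbols of type $S^2_{1,0}$, and to $n+4+\epsilon$ in Bony's setting.
As far as we know, these are the best bounds to date, and the least possible
number has remained undetermined.
\par
The same question for $L^2$-boundedness is well understood through the works of
Cordes \cite{Cordes}, Coifman-Meyer \cite{Coifman-Meyer},
Sugimoto \cite{Sugimoto}, Sj\"ostrand \cite{Sjostrand} and
Boulkhemair \cite{Boulkhemair-1}.
Kobayashi-Sugimoto-Tomita \cite{KST} derived the Besov space result of
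\cite{Sugimoto} and the modulation space result of \cite{Sjostrand}
from a single principle. If the Fourier transform of $\sigma$ is supported in
a product $Q\times Q'$ of two members of a covering, then
\begin{equation}\label{principle}
\|\sigma(X,D)\|_{L^2\to L^2}\le C|Q|^{1/2}|Q'|^{1/2}\|\sigma\|_{L^\infty},
\end{equation}
and different coverings give different symbol classes.
\par
In this paper we use that principle to find the exact number of derivatives
needed for \eqref{FP}.
The counts quoted above are sums: four derivatives are spent on positivity,
and a boundedness criterion is then imposed on the fourth derivatives.
It turns out that the two costs need not be added.
For each dyadic part of the symbol, we choose a covering of the Fourier side
adapted to the uncertainty principle.
The piece around the origin carries all the positivity,
and it is smooth enough for Bony's theorem.
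The other pieces are summed by means of \eqref{principle},
regardless of their sign.
\par
For integers $s,p,q$, we denote by $C^sS^m_{\rho,\delta}$ and
$C^{p,q}S^m_{\rho,\delta}$ the classes of symbols satisfying
\[
|\partial_x^\beta\partial_\xi^\gamma a(x,\xi)|
\le C\langle\xi\rangle^{m+\delta|\beta|-\rho|\gamma|}
\]
for $|\beta|+|\gamma|\le s$, and for $|\beta|\le p$, $|\gamma|\le q$,
respectively. Non-integer indices refer to H\"older regularity,
as explained in Section \ref{section2}.
The main theorem reads as follows.

\begin{thm}\label{thm1}
\begin{enumerate}
\item
Let $0<m\le2$ and $s>0$. The inequality \eqref{FP} holds for every
non-negative $a\in C^sS^m_{1,0}$ if and only if
\[
s\ge 2m\quad\text{and}\quad s>m+n/2.
\]
\item
Let $p,q\ge0$. The inequality \eqref{FP} holds for every
non-negative $a\in C^{p,q}S^2_{1,0}$ if and only if
$p\ge4$, $q\ge4$ and $q>n/2$.
\end{enumerate}
\end{thm}

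With $m=2$, we see that the Fefferman-Phong inequality needs exactly
$\max\{4,[n/2]+3\}$ whole derivatives, in place of the $[n/2]+5$ given by
\cite{Boulkhemair-2}.
In particular, four derivatives suffice if and only if $n\le3$.
The case $m=1$ gives the exact count for the sharp G\aa rding inequality,
also for systems (Remark \ref{systems}).
\par
The sufficiency in both parts comes from one criterion, which covers
mixed regularity and all types $(\rho,\delta)$ with $\delta<\rho$.
For a finite set $\Gamma\subset[0,\infty)^2$, put
$C^\Gamma=\bigcap_{(p,q)\in\Gamma}C^{p,q}$.
Let $N(\Gamma)$ be the Newton polygon of $\Gamma$, that is, the set of points
of $\R^2$ which lie, componentwise, below some point of the convex hull of
$\Gamma$.

\begin{thm}\label{thm2}
Let $0\le\delta<\rho\le1$ and $0<\kappa\le2$, and set
\begin{equation}\label{parameters}
m=\kappa(\rho-\delta),\qquad
\theta=\frac{\rho-\delta}{1-\delta},\qquad
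p_*=\theta\kappa+(1-\theta)\frac n2 .
\end{equation}
Assume that $N(\Gamma)$ contains $(2\kappa,0)$ and $(0,2\kappa)$, and let
$X=C^{2\kappa}\cap C^\Gamma$.
Then \eqref{FP} holds for every non-negative $a\in XS^m_{\rho,\delta}$
if and only if $(p_*,n/2)$ is an interior point of $N(\Gamma)$.
In that case, the constant in \eqref{FP} is at most a fixed multiple of
$\|a\|_{XS^m_{\rho,\delta}}$.
\end{thm}

In Bony's setting, the same splitting combines with the product
$\alpha$-modulation spaces of \cite{KST}. We abbreviate their space
$M^{(\infty,\infty),(1,1)}_{(\alpha n/2,\alpha n/2),(\alpha,\alpha)}$
to $M_\alpha$, and write $a^\sharp$ for the high frequency part of $a$
(see \eqref{sharp}).

\begin{thm}\label{thm3}
\begin{enumerate}
\item
Let $0\le\alpha\le1$. There is a constant $C>0$ such that
\[
\re\langle\Op_\tau(a)f,f\rangle
\ge-C\left(\|\nabla^4a\|_{L^\infty}+\|a^\sharp\|_{M_\alpha}\right)\|f\|_{L^2}^2
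\]
for all non-negative $a$ with $\nabla^4a\in L^\infty(\R^{2n})$
and all $f\in\calS(\R^n)$.
\item
Let $s\ge4$. The inequality \eqref{FP} holds for every non-negative $a$ with
$\nabla^4a\in C^{s-4}(\R^{2n})$ if and only if $s>n$.
\end{enumerate}
\end{thm}

For $\alpha=0$, part (1) moves the Sj\"ostrand condition of
\cite{Lerner-Morimoto} from $\nabla^4a$ to $a^\sharp$, which saves four
derivatives. Part (2) replaces the count $n+4+\epsilon$ of
\cite{Boulkhemair-2} by the optimal one, $\max\{4,n+\epsilon\}$.
\par
Bony's theorem is the only deep result that we quote.
Splitting a rough symbol into a smooth part and a remainder is an old device.
It goes back to Kumano-go and Nagase \cite{Kumano-go-Nagase}, and it was applied
to lower bounds, in the variable $x$, in \cite{Tataru}.
The counterexamples in Lemmas \ref{ex1} and \ref{ex2} adapt the
unbounded operators of H\"ormander \cite{Hormander-2}, Ching \cite{Ching} and
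Coifman-Meyer \cite{Coifman-Meyer}.
The positive parts of Theorems \ref{thm1} and \ref{thm2} are proved in
Section \ref{section3}, those of Theorem \ref{thm3} in Section \ref{section4},
and all the ``only if'' parts in Appendix \ref{appendix}.

\section{Preliminaries}\label{section2}
We write $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and $D=-i\nabla$.
The $L^2$ inner product is $\langle\cdot,\cdot\rangle$, the norm of an operator
$T$ on $L^2(\R^n)$ is $\|T\|$, and $[t]$ is the integer part of $t$.
For a symbol $\sigma(x,\xi)$, the partial Fourier transforms are
$\calF_1\sigma(y,\xi)$ and $\calF_2\sigma(x,\eta)$.
By the \emph{spectrum} of $\sigma$ we mean the support of
$\calF_1\calF_2\sigma(y,\eta)$.
\par
For $\sigma\in\calS'(\R^{2n})$, the operator $\Op_\tau(\sigma)$ has the kernel
\begin{equation}\label{kernel}
K(x,z)=(\calF_2^{-1}\sigma)\big((1-\tau)x+\tau z,\,x-z\big).
\end{equation}
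Equivalently, for $f,g\in\calS(\R^n)$,
\begin{equation}\label{form}
\langle\Op_\tau(\sigma)f,g\rangle
=\frac1{(2\pi)^{2n}}\iint\calF_1\sigma(y,\xi)\,\widehat f(\xi-\tau y)\,
\overline{\widehat g(\xi+(1-\tau)y)}\,dy\,d\xi
\end{equation}
in the sense of distributions.
This is the pairing of $\sigma$ with a Schwartz function, so we may
substitute any decomposition of $\sigma$ which converges in $\calS'$.
If $\lambda>0$ and $Uf(x)=\lambda^{n/2}e^{i\xi_0\cdot x}f(\lambda x)$, then
\begin{equation}\label{covariance}
U^*\Op_\tau\big(\sigma(\lambda x,(\xi-\xi_0)/\lambda)\big)U=\Op_\tau(\sigma).
\end{equation}
We also recall that
\begin{equation}\label{change}
\Op_\tau(\sigma)=\Op_{1/2}\big(e^{i(\tau-1/2)D_x\cdot D_\xi}\sigma\big),
\qquad
\Op_{1/2}(\sigma)^*=\Op_{1/2}(\overline\sigma).
\end{equation}
\par
Fix a radial, radially non-increasing $\varphi_0\in C_c^\infty(\R^n)$ which
equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$.
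For $j\ge1$, the function
$\varphi_j(\xi)=\varphi_0(2^{-j}\xi)-\varphi_0(2^{1-j}\xi)$ is non-negative and
supported in $2^{j-1}\le|\xi|\le2^{j+1}$.
For $k\ge0$, we let
\[
\Delta_k=\varphi_k(D_x),\quad S_k=\varphi_0(2^{-k}D_x),\quad
\Delta_k'=\varphi_k(D_\xi),\quad S_k'=\varphi_0(2^{-k}D_\xi)
\]
act on symbols. These operators are uniformly bounded on $L^\infty$. We set
\begin{equation}\label{sharp}
a^\sharp=a-S_0S_0'a .
\end{equation}
\par
Next we define the symbol classes.
For $p\ge0$, let $\calD^p$ consist of the distributional derivatives
$\partial^\beta$ with $|\beta|\le p$ and, when $p$ is not an integer,
also of the operators
\[
f\mapsto|u|^{[p]-p}\big(\partial^\beta f(\cdot+u)-\partial^\beta f\big),
\qquad |\beta|=[p],\quad u\ne0 .
\]
For a function $b$ on $\R^{2n}$, put
\[
\|b\|_{C^s}=\sup_{L\in\calD^s}\|Lb\|_{L^\infty},\qquad
\|b\|_{C^{p,q}}=\sup_{L\in\calD^p,\,L'\in\calD^q}\|L_xL'_\xi b\|_{L^\infty}.
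\]
In the first norm $L$ acts in all $2n$ variables.
These spaces decrease as the indices increase, and
$C^s\subset C^{s,0}\cap C^{0,s}$.
Let $X$ be a finite intersection of such spaces, and let
$0\le\delta\le\rho\le1$. The class $XS^m_{\rho,\delta}$ is defined by the norm
\begin{equation}\label{bj}
\|a\|_{XS^m_{\rho,\delta}}=\sup_{j\ge0}\|b_j\|_X,\qquad
b_j(x,\xi)=2^{-jm}\varphi_j(2^{j\rho}\xi)\,a(2^{-j\delta}x,2^{j\rho}\xi).
\end{equation}
The derivatives of $\varphi_j(2^{j\rho}\xi)$ are bounded uniformly in $j$.
By Leibniz's rule, the definition therefore agrees with that of
Section \ref{section1} for integer indices.
\par
For $\alpha$-coverings $\calQ$ of $\R^n$ and their partitions of unity
$\{\psi_Q\}_{Q\in\calQ}$, we refer to \cite[Section 2]{KST}.
We need only three facts recorded there.
The function $\psi_Q$ is supported in $Q$.
Each $Q$ lies in a ball of radius $R_Q$ with $1\le R_Q^n\le C|Q|$.
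Finally, $\sigma=\sum_{Q,Q'}\psi_Q(D_x)\psi_{Q'}(D_\xi)\sigma$ in $\calS'$.
Up to equivalence,
\[
\|\sigma\|_{M_\alpha}=\sum_{Q,Q'\in\calQ}|Q|^{1/2}|Q'|^{1/2}
\|\psi_Q(D_x)\psi_{Q'}(D_\xi)\sigma\|_{L^\infty}.
\]
Thus $M_0=M^{\infty,1}(\R^{2n})$, while
$\|\sigma\|_{M_1}\asymp
\sum_{k,l\ge0}2^{(k+l)n/2}\|\Delta_k\Delta_l'\sigma\|_{L^\infty}$.
\par
The elementary properties of the H\"older classes which we use are collected
in the next lemma.

\begin{lem}\label{holder}
\begin{enumerate}
\item
If $(p,q)\in N(\Gamma)$, then
$\|\Delta_k\Delta_l'b\|_{L^\infty}\le C2^{-kp-lq}\|b\|_{C^\Gamma}$.
\item
If $0<s\le4$, then
\begin{gather*}
\|\Delta_kb\|_{L^\infty}+\|\Delta_k'b\|_{L^\infty}
+\|b-S_kS_k'b\|_{L^\infty}\le C2^{-sk}\|b\|_{C^s},\\
\|\nabla^4S_kS_k'b\|_{L^\infty}\le C2^{(4-s)k}\|b\|_{C^s}.
\end{gather*}
\item
If $\lambda_1,\lambda_2\ge1$ and
$|\partial_x^\beta\partial_\xi^\gamma b|
\le C_{\beta,\gamma}A\lambda_1^{|\beta|}\lambda_2^{|\gamma|}$
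for all $\beta,\gamma$, then
\[
\|b\|_{C^{p,q}}\le CA\lambda_1^p\lambda_2^q,\qquad
\|b\|_{C^s}\le CA\max\{\lambda_1,\lambda_2\}^s .
\]
\item
Let $a_j$, $j\ge1$, be supported in $2^{j-1}\le|\xi|\le2^{j+1}$.
If the functions $2^{-jm}a_j(2^{-j\delta}x,2^{j\rho}\xi)$ are bounded in $X$,
then $\sum_ja_j\in XS^m_{\rho,\delta}$.
The class $XS^m_{\rho,\delta}$ also contains the elements of $X$ which
vanish for large $|\xi|$ and, if $m\ge0$, the constants.
\end{enumerate}
\end{lem}

\begin{proof}
For $k\ge1$, all moments of the kernel of $\Delta_k$ vanish.
Hence Taylor's formula gives
$\|\Delta_kf\|_{L^\infty}\le C2^{-kp}\sup_{L\in\calD^p}\|Lf\|_{L^\infty}$,
and this is trivial for $k=0$.
Applying it in $x$ and then in $\xi$, we get (1) for $(p,q)\in\Gamma$.
Geometric means extend the bound to the convex hull of $\Gamma$, and then to
$N(\Gamma)$ because $k,l\ge0$.
\par
The first estimate in (2) follows in the same way, since the kernel of
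$S_kS_k'$ has integral one and its other moments vanish.
For the second, we let the derivatives fall on $b$ if $s=4$.
If $s<4$, we let them fall on the kernel, which then annihilates
polynomials of degree at most three, and use Taylor's formula again.
\par
Part (3) follows from the mean value theorem and the inequality
$\min\{1,\lambda|u|\}\le(\lambda|u|)^t$, $0<t<1$.
For (4), note that $\varphi_ia_j=0$ when $|i-j|\ge2$.
Moreover, multiplication by $\varphi_i(2^{i\rho}\xi)$ and dilations of $x$ and
$\xi$ by factors in a compact subset of $(0,\infty)$ are uniformly bounded on $X$.
\end{proof}

\section{Lower bounds and H\"ormander classes}\label{section3}
Here we prove the ``if'' parts of Theorems \ref{thm1} and \ref{thm2}.
Four lemmas are needed. The first two are versions for $\Op_\tau$ of
\cite[Lemma 2.2.3]{Sugimoto} and of the estimate \eqref{principle} in
\cite{KST}. For the Weyl quantization, compare \cite{Boulkhemair-1}.

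\begin{lem}\label{lemA}
For every $R>0$,
\[
\|\Op_\tau(\sigma)\|\le CR^{n/2}\sup_{x\in\R^n}\sum_{|\gamma|\le n+1}
R^{-|\gamma|}\|\partial_\xi^\gamma\sigma(x,\cdot)\|_{L^2},
\]
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
By \eqref{covariance} we may take $R=1$. Denote the supremum by $A$.
Plancherel's theorem gives
\[
\int\langle t\rangle^{2n+2}|\calF_2^{-1}\sigma(w,t)|^2\,dt\le CA^2
\qquad\text{for all $w\in\R^n$}.
\]
Let $I_\mu=\mu+[0,1)^n$, $\mu\in\Z^n$.
The map $(x,z)\mapsto(w,t)=((1-\tau)x+\tau z,x-z)$ preserves measure.
If $x\in I_\mu$ and $z\in I_\nu$, then $w$ stays in a unit cube and
$\langle t\rangle\asymp\langle\mu-\nu\rangle$.
Hence the kernel \eqref{kernel} satisfies
$\|K\|_{L^2(I_\mu\times I_\nu)}\le CA\langle\mu-\nu\rangle^{-n-1}$, and
\[
|\langle\Op_\tau(\sigma)f,g\rangle|
\le CA\sum_{\mu,\nu}\langle\mu-\nu\rangle^{-n-1}
\|f\|_{L^2(I_\nu)}\|g\|_{L^2(I_\mu)}
\le CA\|f\|_{L^2}\|g\|_{L^2}.\qedhere
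\]
\end{proof}

\begin{lem}\label{lemB}
If the spectrum of $\sigma\in L^\infty(\R^{2n})$ is contained in
$\{|y-y_0|\le R_1,\ |\eta-\eta_0|\le R_2\}$, where $R_1,R_2>0$, then
\[
\|\Op_\tau(\sigma)\|\le C(1+R_1R_2)^{n/2}\|\sigma\|_{L^\infty},
\]
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Multiplying a symbol by $e^{i(y_0\cdot x+\eta_0\cdot\xi)}$ replaces its kernel
$K(x,z)$ by
\[
e^{i(1-\tau)y_0\cdot x}\,K\big(x+\tau\eta_0,\,z-(1-\tau)\eta_0\big)\,
e^{i\tau y_0\cdot z},
\]
which does not change the operator norm. So we may assume $y_0=\eta_0=0$.
By \eqref{covariance}, we may also replace $(R_1,R_2)$ by $(1,R)$, where
$R=1+R_1R_2$.
\par
Take $\psi\in C_c^\infty$ supported in $[-1,1]^n$ with
$\sum_{\nu\in\Z^n}\psi(\cdot-\nu)=1$, and set
$\sigma_\nu(x,\xi)=\sigma(x,\xi)\psi(\xi-\nu)$.
Bernstein's inequality gives
$\|\partial_\xi^\gamma\sigma_\nu(x,\cdot)\|_{L^2}
\le C_\gamma R^{|\gamma|}\|\sigma\|_{L^\infty}$.
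Therefore $\|\Op_\tau(\sigma_\nu)\|\le CR^{n/2}\|\sigma\|_{L^\infty}$
by Lemma \ref{lemA}.
On the support of $\calF_1\sigma_\nu$, both $\xi-\tau y$ and $\xi+(1-\tau)y$
lie in $\nu+[-2,2]^n$. If $\chi\in C_c^\infty$ equals one on $[-3,3]^n$, it
follows from \eqref{form} that
\[
\langle\Op_\tau(\sigma)f,g\rangle
=\sum_\nu\langle\Op_\tau(\sigma_\nu)\chi(D-\nu)f,\chi(D-\nu)g\rangle .
\]
We conclude by the Cauchy-Schwarz inequality, since
$\sum_\nu\|\chi(D-\nu)f\|_{L^2}^2\le C\|f\|_{L^2}^2$.
\end{proof}

\begin{lem}[Bony \cite{Bony}, Lerner-Morimoto \cite{Lerner-Morimoto}]\label{lemBony}
There are constants $C$ and $N$, depending only on $n$, with the following property.
If $\sigma\in C^\infty(\R^{2n})$ is non-negative and its derivatives of
all orders $\ge4$ are bounded, then
\[
\langle\Op_{1/2}(\sigma)f,f\rangle
\ge-C\max_{4\le k\le N}\|\nabla^k\sigma\|_{L^\infty}\|f\|_{L^2}^2
\qquad\text{for all $f\in\calS(\R^n)$}.
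\]
\end{lem}

The value of $N$ plays no role below.

\begin{lem}\label{lemC}
Let $\sigma\in\calS'(\R^{2n})$ be a real function with spectrum in
$\{|y|\le2,\ |\eta|\le2\}$.
If $\sigma\ge-A$ and $\|\nabla^4\sigma\|_{L^\infty}\le A$, then
\[
\re\langle\Op_\tau(\sigma)f,f\rangle\ge-CA\|f\|_{L^2}^2
\qquad\text{for all $f\in\calS(\R^n)$},
\]
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
By Bernstein's inequality, $\|\nabla^k\sigma\|_{L^\infty}\le C_kA$ for $k\ge4$.
Lemma \ref{lemBony} applied to $\sigma+A$ settles the case $\tau=1/2$.
In general, \eqref{change} shows that
\[
\re\langle\Op_\tau(\sigma)f,f\rangle
=\langle\Op_{1/2}(\sigma+r)f,f\rangle,\qquad
r=\big(\cos((\tau-1/2)D_x\cdot D_\xi)-1\big)\sigma .
\]
Near the spectrum of $\sigma$ we can write
$\cos((\tau-1/2)y\cdot\eta)-1=(y\cdot\eta)^2w(y,\eta)$ with
$w\in C_c^\infty(\R^{2n})$.
Hence $r=w(D_x,D_\xi)(D_x\cdot D_\xi)^2\sigma$ and $\|r\|_{L^\infty}\le CA$.
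The spectrum of $r$ is contained in that of $\sigma$, so
$\|\Op_{1/2}(r)\|\le CA$ by Lemma \ref{lemB}.
\end{proof}

\medskip
\noindent
{\it Proof of the ``if'' part of Theorem \ref{thm2}.}
Let $a\ge0$ and $\|a\|_{XS^m_{\rho,\delta}}\le1$.
The functions $b_j$ in \eqref{bj} are then non-negative, and $\|b_j\|_X\le1$.
By assumption, $(p_*+\epsilon,n/2+\epsilon)\in N(\Gamma)$ for some $\epsilon>0$.
Lemma \ref{holder} (1) gives
\begin{equation}\label{decay}
\|\Delta_k\Delta_l'b_j\|_{L^\infty}\le C2^{-(p_*+\epsilon)k-(n/2+\epsilon)l}.
\end{equation}
All constants below are independent of $a$, $j$, $k$ and $l$.
For a given $j$, we write $d=j(\rho-\delta)$ and $d'=j(1-\delta)$, so that
\begin{equation}\label{dd}
jm=\kappa d,\qquad d=\theta d',\qquad p_*d'=\kappa d+\frac n2(d'-d).
\end{equation}
For a function $c$ on $\R^{2n}$, set
\[
T_j(c)=2^{\kappa d}\Op_\tau\big(c(2^{j\delta}x,2^{-j\rho}\xi)\big).
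\]
Then $\langle\Op_\tau(a)f,f\rangle=\sum_{j\ge0}\langle T_j(b_j)f,f\rangle$.
If the spectrum of $c$ lies in $\{|y|\le2^{k+1},\ |\eta|\le2^{l+1}\}$,
Lemma \ref{lemB} yields
\begin{equation}\label{key}
\|T_j(c)\|\le C2^{\kappa d+\frac n2\max\{k+l-d,\,0\}}\|c\|_{L^\infty}.
\end{equation}
\par
Put $k_0=[d/2]$ and $k_1=[d']-3$.
Since $d\le d'$ and $\delta<1$, there is $j_0\ge1$ such that $k_0\le k_1$
for $j\ge j_0$. For these $j$ we decompose
$b_j=b_j^0+b_j^1+b_j^2+b_j^3$, where
\begin{align*}
b_j^0&=S_{k_0}S_{k_0}'b_j,\\
b_j^1&=\sum_{k_0<k\le\min\{k_1,d\}}\Delta_kS'_{[d]-k}b_j
+\sum_{k_0<l\le d}S_{[d]-l}\Delta_l'b_j,\\
b_j^2&=\sum_{k\le k_1,\ k+l>d}\Delta_k\Delta_l'b_j,\qquad\qquad
b_j^3=\sum_{k>k_1}\sum_{l\ge0}\Delta_k\Delta_l'b_j .
\end{align*}
To check the identity, observe that a pair $(k,l)$ with $k+l\le d$ has at most
one entry larger than $k_0$.
Thus $b_j^0+b_j^1$ contains each term $\Delta_k\Delta'_lb_j$ with $k\le k_1$ and
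$k+l\le d$ exactly once. In particular,
$b_j^0+b_j^1+b_j^2=S_{k_1}b_j$.
For $j<j_0$, we redefine $k_1=-1$ and put $b_j^3=b_j$.
\par
We begin with $b_j^0$, the only place where the sign of $a$ is used.
By \eqref{covariance}, $T_j(b_j^0)$ is conjugate, through a unitary dilation,
to $\Op_\tau(\sigma)$ with
\[
\sigma(x,\xi)=2^{\kappa d}\,b_j^0(2^{-d/2}x,2^{-d/2}\xi).
\]
This symbol is real, and its spectrum lies in $\{|y|\le2,\ |\eta|\le2\}$.
Since $b_j\ge0$, Lemma \ref{holder} (2) with $s=2\kappa$ gives
\[
\sigma\ge-C2^{\kappa d-2\kappa k_0}\ge-C,\qquad
\|\nabla^4\sigma\|_{L^\infty}\le C2^{\kappa d-2d+(4-2\kappa)k_0}\le C .
\]
Hence, by Lemma \ref{lemC},
\begin{equation}\label{b0}
\re\langle T_j(b_j^0)f,f\rangle\ge-C\|f\|_{L^2}^2 .
\end{equation}
\par
Each term of $b_j^1$ falls under \eqref{key} with $k+l\le d$.
Using Lemma \ref{holder} (2) again, we obtain
\begin{equation}\label{b1}
\|T_j(b_j^1)\|\le C\sum_{k>d/2}2^{\kappa d-2\kappa k}\le C .
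\end{equation}
\par
For $b_j^2$ we distinguish two cases. Let $k\le k_1$ and $k+l>d$.
If $n<2\kappa$, we use the bound
$\|\Delta_k\Delta_l'b_j\|_{L^\infty}\le C2^{-2\kappa\max\{k,l\}}$
and the identity $2\max\{k,l\}=k+l+|k-l|$. Then \eqref{key} gives
\[
\|T_j(\Delta_k\Delta_l'b_j)\|\le C2^{-(\kappa-n/2)(k+l-d)-\kappa|k-l|}.
\]
If $n\ge2\kappa$, we use \eqref{decay} instead.
Since $n/2-p_*=\theta(n/2-\kappa)$ and $\theta k\le\theta d'=d$, we get
\[
\|T_j(\Delta_k\Delta_l'b_j)\|
\le C2^{(n/2-\kappa)(\theta k-d)-\epsilon(k+l)}\le C2^{-\epsilon(k+l)}.
\]
In both cases the sum over $(k,l)$ is bounded uniformly in $j$, so that
\begin{equation}\label{b2}
\|T_j(b_j^2)\|\le C .
\end{equation}
\par
For $b_j^3$ we use the size of the support in $\xi$ instead of the size of
the spectrum in $y$.
The function $b_j^3$ is obtained from $b_j$ by an operator acting only in $x$,
so it vanishes for $|\xi|>2^{d'-d+1}$.
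With $\omega(\xi)=\varphi_0(2^{d-d'-1}\xi)$, we therefore have
\[
b_j^3=\sum_{k>k_1}\sum_{l\ge0}\omega\,\Delta_k\Delta_l'b_j .
\]
The symbol $(\omega\,\Delta_k\Delta_l'b_j)(2^{j\delta}x,2^{-j\rho}\xi)$
vanishes for $|\xi|>2^{j+2}$.
By Bernstein's inequality, its $\xi$-derivatives of order $|\gamma|$ are bounded by
$C_\gamma R^{|\gamma|}\|\Delta_k\Delta_l'b_j\|_{L^\infty}$, where $R=2^{l-j\rho}$.
As $2^jR=2^{l+d'-d}$, Lemma \ref{lemA}, \eqref{dd} and \eqref{decay} show that
\[
\|T_j(\omega\,\Delta_k\Delta_l'b_j)\|
\le C2^{p_*d'+nl/2}\|\Delta_k\Delta_l'b_j\|_{L^\infty}
\le C2^{p_*d'-(p_*+\epsilon)k-\epsilon l}.
\]
Summing over $k>k_1$ and $l\ge0$, we find
$\|T_j(b_j^3)\|\le C2^{-\epsilon(1-\delta)j}$ for all $j\ge0$. Hence
\begin{equation}\label{b3}
\sum_{j\ge0}\|T_j(b_j^3)\|\le C .
\end{equation}
\par
It remains to add up the parts $S_{k_1}b_j$ for $j\ge j_0$.
The partial Fourier transform $\calF_1$ of the symbol of $T_j(S_{k_1}b_j)$ is
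supported in $\{|y|\le2^{j-2},\ 2^{j-1}\le|\xi|\le2^{j+1}\}$.
Let $\chi\in C_c^\infty(\R^n\setminus\{0\})$ equal one for $1/8\le|\xi|\le8$,
and set $f_j=\chi(2^{-j}D)f$.
By \eqref{form} and \eqref{b0}--\eqref{b2},
\[
\re\langle T_j(S_{k_1}b_j)f,f\rangle
=\re\langle T_j(b_j^0+b_j^1+b_j^2)f_j,f_j\rangle\ge-C\|f_j\|_{L^2}^2 .
\]
Since $\sum_j\|f_j\|_{L^2}^2\le C\|f\|_{L^2}^2$, this and \eqref{b3}
give \eqref{FP}. \qed

\medskip
\noindent
{\it Proof of the ``if'' parts of Theorem \ref{thm1}.}
We apply Theorem \ref{thm2} with $(\rho,\delta)=(1,0)$ and $\kappa=m$,
so that $(p_*,n/2)=(m,n/2)$.
For (1), take $\Gamma=\{(s,0),(0,s)\}$.
Then $C^s\subset C^{2m}\cap C^\Gamma$ because $s\ge2m$, and $(m,n/2)$ is
interior to $N(\Gamma)$ because $m+n/2<s$.
For (2), take $\Gamma=\{(p,q)\}$.
Then $C^{p,q}\subset C^4$, and $(2,n/2)$ is interior to $N(\Gamma)$. \qed

\begin{rem}\label{systems}
If $\kappa\le1$, the proof also applies to symbols whose values are
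non-negative Hermitian matrices of a fixed size.
Lemmas \ref{lemA} and \ref{lemB} are used entry by entry, and only
\eqref{b0} needs a new argument.
The proof of Lemma \ref{holder} (2) now gives
$\|\nabla^2b_j^0\|_{L^\infty}\le C2^{(2-2\kappa)k_0}$, so the symbol $\sigma$
associated with $b_j^0$ satisfies $\sigma\ge-C$ and
$\|\nabla^2\sigma\|_{L^\infty}\le C$.
Let $G=\pi^{-n}e^{-|x|^2-|\xi|^2}$.
The operator $\Op_{1/2}(G*\sigma)$ is the anti-Wick quantization of $\sigma$,
hence is bounded below by $-C$.
The multiplier $e^{i(\tau-1/2)y\cdot\eta}-\widehat G(y,\eta)$ vanishes to second
order at the origin. By \eqref{change} and Lemma \ref{lemB}, it follows that
$\|\Op_\tau(\sigma)-\Op_{1/2}(G*\sigma)\|\le C$.
Thus Theorem \ref{thm1} (1) with $m\le1$ holds for systems as well.
\end{rem}

\section{Lower bounds and $\alpha$-modulation spaces}\label{section4}
We turn to the positive statements of Theorem \ref{thm3}.
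The following lemma is \cite[Theorem 1.1]{KST} when $\tau=0$.

\begin{lem}\label{lemM}
For $0\le\alpha\le1$, we have $\|\Op_\tau(\sigma)\|\le C\|\sigma\|_{M_\alpha}$.
\end{lem}

\begin{proof}
The spectrum of $\sigma_{Q,Q'}=\psi_Q(D_x)\psi_{Q'}(D_\xi)\sigma$ lies in a
product of balls of radii $R_Q,R_{Q'}\ge1$. By Lemma \ref{lemB},
$\|\Op_\tau(\sigma_{Q,Q'})\|\le C|Q|^{1/2}|Q'|^{1/2}\|\sigma_{Q,Q'}\|_{L^\infty}$.
It suffices to sum over $Q$ and $Q'$.
\end{proof}

\medskip
\noindent
{\it Proof of Theorem \ref{thm3} (1) and of the ``if'' part of (2).}
Since $\nabla^4a$ is bounded, $a$ has polynomial growth, and
$\sigma=S_0S_0'a$ is well defined.
The kernel of $S_0S_0'$ reproduces polynomials.
Taylor's formula therefore gives
\[
\|a^\sharp\|_{L^\infty}+\|\nabla^4\sigma\|_{L^\infty}\le C\|\nabla^4a\|_{L^\infty},
\]
and so $\sigma=a-a^\sharp\ge-C\|\nabla^4a\|_{L^\infty}$.
Applying Lemma \ref{lemC} to $\sigma$ and Lemma \ref{lemM} to $a^\sharp$,
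we obtain (1).
\par
Suppose now that $\nabla^4a\in C^{s-4}$ and $s>n$.
Then $a^\sharp\in L^\infty$ and $\nabla^4a^\sharp\in C^{s-4}$, so
$a^\sharp\in C^s$ by the Landau-Kolmogorov inequality.
Lemma \ref{holder} (1) with $\Gamma=\{(s,0),(0,s)\}$ gives
$\|\Delta_k\Delta_l'a^\sharp\|_{L^\infty}\le C2^{-s(k+l)/2}$.
Hence $a^\sharp\in M_1$, and (1) applies. \qed

\appendix
\section{The optimality of the regularity conditions}\label{appendix}
We call $a$ a \emph{counterexample} if $a\in C^\infty(\R^{2n})$, $a\ge0$, and
\eqref{FP} fails for every constant $C$.
Let $e_1=(1,0,\dots,0)$. Fix $\psi\in C_c^\infty(\R^n)$ with $0\le\psi\le1$,
which equals one for $|\xi|\le1/16$ and vanishes for $|\xi|\ge1/8$.
The first two lemmas show that the point $(p_*,n/2)$ is critical.

\begin{lem}\label{ex1}
Let $0\le\delta\le\rho\le1$, $\delta<1$, $0<\kappa\le2$ and $t\ge0$, and
define $m$ and $p_*$ by \eqref{parameters}.
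There is a counterexample which belongs to $C^{p,q}S^m_{\rho,\delta}$ whenever
$p+tq\le p_*+tn/2$, and to $C^sS^m_{\rho,\delta}$ whenever
$s\max\{1,t\}\le p_*+tn/2$.
\end{lem}

\begin{proof}
For $j\ge1$, put
\[
\lambda_j=2^{j(1-\delta)},\qquad \ell_j=2^{-j\rho}\lambda_j^t,\qquad
N_j=2^j\ell_j\ge1 .
\]
Let $\Lambda_j$ be a maximal $\ell_j^{-1}$-separated subset of the ball
$\{|\nu-2^je_1|\le2^{j-3}\}$. Then $\sharp\Lambda_j\asymp N_j^n$.
With $\nu'=\nu/(1-\tau)$, we define
\[
r_j(x,\xi)=N_j^{-n/2}\sum_{\nu\in\Lambda_j}\cos(\nu'\cdot x)\,
\psi(\ell_j(\xi-\nu)),\qquad r=\sum_{j\ge1}r_j,\qquad a=1-r .
\]
The terms of $r_j$ have disjoint supports in $\xi$, all contained in
$\{|\xi-2^je_1|\le2^{j-2}\}$, and these balls are disjoint for different $j$.
So $a$ is smooth and non-negative.
By \eqref{dd}, $2^{-jm}N_j^{-n/2}=\lambda_j^{-p_*-tn/2}$. Consequently
\[
\big|\partial_x^\beta\partial_\xi^\gamma
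\big[2^{-jm}r_j(2^{-j\delta}x,2^{j\rho}\xi)\big]\big|
\le C_{\beta,\gamma}\,\lambda_j^{-p_*-tn/2}\,\lambda_j^{|\beta|}\,
\lambda_j^{t|\gamma|}.
\]
By Lemma \ref{holder} (3) and (4), $a$ belongs to the stated classes.
\par
Given $J\ge1$, choose $u\in\calS(\R^n)$ with $\|u\|_{L^2}=1$ and
$\widehat u\ge0$, and set
\[
f=u+J^{-1/2}\sum_{j=1}^J(\sharp\Lambda_j)^{-1/2}
\sum_{\nu\in\Lambda_j}e^{i\nu'\cdot x}u .
\]
We take $\widehat u$ supported in so small a ball about the origin that
the summands have disjoint Fourier supports, and that $\psi(\ell_j\,\cdot)=1$
on this ball for $j\le J$. Then $\|f\|_{L^2}^2=2$ and $\widehat f\ge0$.
Since $\calF_1r$ is a positive measure, every contribution to
$\langle\Op_\tau(r)f,f\rangle$ in \eqref{form} is non-negative.
The symbol $e^{-i\nu'\cdot x}\psi(\ell_j(\xi-\nu))$, with $\nu\in\Lambda_j$ and
$j\le J$, contributes
\[
\frac1{(2\pi)^n}\int\psi(\ell_j\zeta)\,\widehat f(\zeta+\nu')\,
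\widehat f(\zeta)\,d\zeta\ge J^{-1/2}(\sharp\Lambda_j)^{-1/2}.
\]
It follows that
\[
\langle\Op_\tau(r)f,f\rangle
\ge\frac12J^{-1/2}\sum_{j=1}^JN_j^{-n/2}(\sharp\Lambda_j)^{1/2}\ge cJ^{1/2}
\]
with $c>0$ independent of $J$.
Thus $\langle\Op_\tau(a)f,f\rangle\le2-cJ^{1/2}\to-\infty$ as $J\to\infty$.
\end{proof}

\begin{lem}\label{ex2}
There is a counterexample which belongs to
$(C^{p,n/2}\cap C^{n/2})S^m_{\rho,\delta}$ for all $p\ge0$, $m\ge0$ and
$0\le\delta\le\rho\le1$.
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(\R^n)$ be real and even, with $|\chi|\le1$,
$\calF^{-1}\chi\ge0$ and $\calF^{-1}\chi(0)>0$.
A multiple of $\psi_0*\psi_0$, with $\psi_0\not\equiv0$ non-negative, even and in
$C_c^\infty$, will do. Define
\[
r(x,\xi)=\sum_{\nu\in\Z^n\setminus\{0\}}|\nu|^{-n/2}\,
\psi(x-(1-\tau)\nu)\cos(\nu\cdot\xi)\,\chi(\xi),\qquad a=1-r .
\]
The terms have disjoint supports in $x$, so $a$ is smooth and non-negative.
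By Lemma \ref{holder} (3) with $\lambda_1=1$ and $\lambda_2=|\nu|$, the terms are
uniformly bounded in $C^{p,n/2}\cap C^{n/2}$.
At most two of them contribute to any difference quotient, so
$r\in C^{p,n/2}\cap C^{n/2}$.
By Lemma \ref{holder} (4), $a$ belongs to the stated classes.
\par
By \eqref{kernel}, the kernel $K$ of $\Op_\tau(r)$ is non-negative.
Moreover, there are $c>0$ and $0<\epsilon\le1/16$ such that
$K(x,z)\ge c|\nu|^{-n/2}$ whenever $|x-\nu|\le\epsilon$, $|z|\le\epsilon$ and
$\nu\ne0$.
Fix a non-negative $u\in C_c^\infty$ supported in $\{|x|\le\epsilon\}$ with
$\|u\|_{L^2}=1$, and set
\[
f=u+L_J^{-1/2}\sum_{0<|\nu|\le J}|\nu|^{-n/2}u(\cdot-\nu),\qquad
L_J=\sum_{0<|\nu|\le J}|\nu|^{-n}.
\]
Then $\|f\|_{L^2}^2=2$, while
$\langle\Op_\tau(r)f,f\rangle\ge c\|u\|_{L^1}^2L_J^{1/2}\to\infty$
as $J\to\infty$.
\end{proof}

The last lemma shows that the regularity used for the central piece $b_j^0$
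cannot be lowered either.

\begin{lem}\label{ex3}
Let $0\le\delta<\rho\le1$, $0<\kappa\le2$ and $m=\kappa(\rho-\delta)$.
The class $XS^m_{\rho,\delta}$ contains a counterexample in each of the
following cases:
\begin{enumerate}
\item
$X=C^s$ with $s<2\kappa$,
\item
$\kappa=2$ and $X=C^{p,q}$ with $\min\{p,q\}<4$.
\end{enumerate}
\end{lem}

\begin{proof}
We first construct a model symbol.
Take $W\in C_c^\infty((-\infty,0))$ with $0\le W(t)\le t^2$ and $W\not\equiv0$,
and let
\[
B(x,\xi)=(\xi_1^2-x_1)^2-W(x_1).
\]
Then $B\ge0$, because $(\xi_1^2-x_1)^2\ge x_1^2$ for $x_1<0$.
The symmetric part of $\Op_\tau(x_1\xi_1^2)$ is $(x_1D_1^2+D_1^2x_1)/2$. Hence
\begin{equation}\label{airy}
\re\langle\Op_\tau(B)F,F\rangle
=\|(D_1^2-x_1)F\|_{L^2}^2-\int W(x_1)|F(x)|^2\,dx .
\end{equation}
The Airy function $v(t)=\mathrm{Ai}(-t)$ solves $(D^2-t)v=0$ and is positive for
$t<0$. It satisfies $|v(t)|\le C$ and $|v'(t)|\le C\langle t\rangle^{1/4}$.
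Let $v_R(t)=v(t)\phi(t/R)$, where $\phi\in C_c^\infty(\R)$ equals one near $0$.
Then $\|(D^2-t)v_R\|_{L^2}^2\le CR^{-1/2}$ for $R\ge1$, whereas
$\int W|v_R|^2\,dt$ is a positive constant for large $R$.
So \eqref{airy} is negative when $F$ is the product of $v_R(x_1)$, with $R$ large,
and a non-zero Schwartz function of the other variables.
By density in $\calS$, we can fix $F\in\calS(\R^n)$ such that
\begin{equation}\label{negative}
\|F\|_{L^2}=1,\qquad \widehat F\in C_c^\infty(\R^n),\qquad
\re\langle\Op_\tau(B)F,F\rangle<0 .
\end{equation}
The symbol $B(\xi,x)$ gives the form
$\|(x_1^2-D_1)F\|_{L^2}^2-\langle W(D_1)F,F\rangle$, which the Fourier transform
turns into \eqref{airy}. So it too satisfies \eqref{negative}, for another $F$.
\par
Let $\Psi(x,\xi)=\psi(x)\psi(\xi)$ and $d=j(\rho-\delta)$.
For large $j$, we shall choose numbers $\ell_j,\epsilon_j\to0$ with
$\ell_j\epsilon_j=2^{-d}$, and smooth functions $c_j\ge0$ which vanish for
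$|\xi|\ge1/8$, such that
\begin{equation}\label{goal}
\sup_j\|c_j\|_X<\infty,\qquad
2^{\kappa d}\re\big\langle\Op_\tau\big(c_j(\ell_jx,\epsilon_j\xi)\big)F,F\big\rangle
\to-\infty .
\end{equation}
Granting this, we put
\[
a(x,\xi)=\sum_{j\ \mathrm{large}}2^{jm}c_j\big(2^{j\delta}x,2^{-j\rho}(\xi-2^je_1)\big).
\]
The $j$-th term is supported in $|\xi-2^je_1|\le2^{j-3}$. Thus $a$ is smooth and
non-negative, and $a\in XS^m_{\rho,\delta}$ by Lemma \ref{holder} (4).
Let
\[
f_j(x)=\mu_j^{n/2}e^{i2^jx_1}F(\mu_jx),\qquad
\mu_j=2^{j\delta}/\ell_j=2^{j\rho}\epsilon_j .
\]
Since $\mu_j=o(2^j)$, the support of $\widehat{f_j}$ lies in the ball
$|\xi-2^je_1|\le2^{j-3}$ for large $j$.
In \eqref{form}, $\xi$ is a convex combination of $\xi-\tau y$ and
$\xi+(1-\tau)y$. Therefore only the $j$-th term of $a$ contributes to
$\langle\Op_\tau(a)f_j,f_j\rangle$.
By \eqref{covariance} and \eqref{goal}, the real part of this quantity tends to
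$-\infty$, and $a$ is a counterexample.
\par
In case (1), dominated convergence allows us to fix $R$ so large that
$B_0=\Psi(\cdot/R)B$ still satisfies \eqref{negative}. We take
\[
\ell_j=\epsilon_j=2^{-d/2},\qquad c_j(x,\xi)=\ell_j^sB_0(x/\ell_j,\xi/\ell_j).
\]
These functions are bounded in $C^s$ by Lemma \ref{holder} (3), and
$2^{\kappa d}\ell_j^s\to\infty$. This proves \eqref{goal}.
\par
In case (2), suppose first that $p<4$. Increasing $p$ if necessary,
we may assume $2\le p<4$.
Define $\ell_j$ and $\epsilon_j$ by $\ell_j\epsilon_j=2^{-d}$ and
$\epsilon_j^4=\ell_j^p$, and let
\begin{align*}
c_j(x,\xi)&=\ell_j^p\,\Psi(x,\xi)\,B(x/\ell_j,\xi/\epsilon_j)\\
&=\Psi(x,\xi)\left(\big(\xi_1^2-\ell_j^{p/2-1}x_1\big)^2
-\ell_j^pW(x_1/\ell_j)\right).
\end{align*}
The polynomial has bounded coefficients. The term containing $W$ is bounded in
$C^{p,q}$ by Lemma \ref{holder} (3) with $\lambda_1=1/\ell_j$ and $\lambda_2=1$.
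Furthermore,
\[
c_j(\ell_jx,\epsilon_j\xi)=\ell_j^p\,\Psi(\ell_jx,\epsilon_j\xi)B(x,\xi),
\qquad 2^{2d}\ell_j^p=\ell_j^{p/2-2}\to\infty .
\]
Now \eqref{goal} follows from \eqref{negative} by dominated convergence.
If $q<4$, we make the same choice of $c_j$ with the roles of $(x,\ell_j,p)$ and
$(\xi,\epsilon_j,q)$ exchanged, starting from the symbol $B(\xi,x)$.
\end{proof}

\medskip
\noindent
{\it Proof of the ``only if'' parts of Theorems \ref{thm1}--\ref{thm3}.}
We start with Theorem \ref{thm2}.
Assume that $(p_*,n/2)$ is not an interior point of the convex set $N(\Gamma)$.
Then there is $(t_1,t_2)\ne(0,0)$ such that
\[
t_1p+t_2q\le t_1p_*+t_2n/2\qquad\text{for all $(p,q)\in N(\Gamma)$}.
\]
We have $t_1,t_2\ge0$, since $N(\Gamma)$ is stable under decreasing either
coordinate. The inequality applies in particular to $(2\kappa,0)$ and
$(0,2\kappa)$.
If $t_1>0$, Lemma \ref{ex1} with $t=t_2/t_1$ therefore gives a counterexample in
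$XS^m_{\rho,\delta}$.
If $t_1=0$, then $2\kappa\le n/2$ and $q\le n/2$ on $\Gamma$, and
Lemma \ref{ex2} gives one.
\par
For Theorem \ref{thm1}, we take $(\rho,\delta)=(1,0)$ and $\kappa=m$.
In part (1), the case $s<2m$ is excluded by Lemma \ref{ex3} (1), and the case
$s\le m+n/2$ by Lemma \ref{ex1} with $t=1$.
In part (2), the case $\min\{p,q\}<4$ is excluded by Lemma \ref{ex3} (2), and
the case $q\le n/2$ by Lemma \ref{ex2}.
\par
Finally, let $4\le s\le n$. Lemma \ref{ex1} with $\rho=\delta=0$ and $t=1$, for
which $m=0$ and $p_*=n/2$, gives a counterexample in $C^sS^0_{0,0}=C^s$.
This finishes the proof of Theorem \ref{thm3} (2). \qed

\end{document}
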